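\documentclass{amsart}
\usepackage{amssymb}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\calU{\mathcal{U}}
\newcommand\pow{\mathcal{P}}
\newcommand\CH{\mathsf{CH}}
\newcommand\MA{\mathsf{MA}}
\newcommand\cl{\operatorname{cl}}
\newcommand\cf{\operatorname{cf}}
\newcommand\rs{\mathbin{\upharpoonright}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\begin{document}

\title{A compact space without converging $\omega$- or $\omega_1$-sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 54D30. Secondary: 03E35, 03E50, 54A20, 54A25, 54A35}

\begin{abstract}
Hu\v{s}ek asked whether every infinite compact Hausdorff space contains a non-trivial converging sequence of length $\omega$ or $\omega_1$. We show that the answer is consistently negative. Over any model of $\square_{\omega_1}$ a ccc poset adds a counterexample, and this can be combined with $\MA+\mathfrak c=\aleph_2$. The space has countable tightness and all its points have character $\aleph_2$. In the positive direction we weaken property~K to the productive ccc in the theorem of Dow and Hart on compact spaces without converging $\omega_1$-sequences.
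\end{abstract}

\maketitle

\section*{Introduction}

Throughout, spaces are Hausdorff and converging sequences are injective. A sequence of limit length converges to $x$ if each neighbourhood of $x$ contains one of its tails. Following Dow and Hart~\cite{DH1} we call a space \emph{$\omega_1$-free} if no $\omega_1$-sequence converges in it. Our subject is a pair of questions recorded in~\cite{JS}.
\begin{description}
\item[Hu\v{s}ek] Must an infinite compact space contain a converging $\omega$-sequence or a converging $\omega_1$-sequence?
\item[Juh\'asz] Must a compact $\omega_1$-free space be first-countable?
\end{description}
A positive answer to the second question implies one to the first. Both answers are positive under $\CH$~\cite{JS} and under $\mathsf{PFA}$~\cite{DH2}. By the main theorem of~\cite{DH1} they are also positive after forcing over a model of $\CH$ with a poset whose quotients by complete suborders of size at most $\aleph_1$ have property~K.

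Juh\'asz, Koszmider and Soukup~\cite{JKS} forced a counterexample to Juh\'asz' question, and a space from~\cite{Dow} is one in a model of $\MA+\mathfrak c=\aleph_2$; see~\cite{DH2}. These spaces contain converging $\omega$-sequences, so they leave Hu\v{s}ek's question open. Our main result settles it.

\begin{maintheorem}\label{A}
Assume $\square_{\omega_1}$. There is a ccc poset that forces the existence of an infinite compact zero-dimensional space with no converging $\omega$-sequences and no converging $\omega_1$-sequences. The space has countable tightness and each of its points has character~$\aleph_2$. If\/ $\mathsf{GCH}$ holds as well, the poset can be chosen to force $\MA+\mathfrak c=\aleph_2$.
\end{maintheorem}

We also extend the main theorem of~\cite{DH1}. A poset is \emph{productively ccc} if its product with every ccc poset is ccc; property~K implies this.

\begin{maintheorem}\label{B}
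Assume $\CH$, and let $\PP$ be a poset such that each complete suborder of size at most $\aleph_1$, the trivial one included, forces its quotient to be productively ccc. Then $\PP$ forces that every compact $\omega_1$-free space is first-countable and L-reflecting, and that every compact space with a small diagonal is metrizable.
\end{maintheorem}

Theorem~\ref{A}, applied over $L$, shows that the word `productively' cannot be omitted here, even if one only wants Hu\v{s}ek's dichotomy.

The space in Theorem~\ref{A} consists of the branches of the full tree of height $\omega_2$ over the Cantor set. At each node a point is replaced by a Cantor set, attached by a generic map. This map splits the $\omega$-sequences that converge to the point. It also makes each new point temporarily a $G_\delta$, which disposes of $\omega_1$-sequences.

Such resolutions go back to Fedorchuk~\cite{Fe}, and generic resolutions along a tree are the T-algebras of Koszmider~\cite{Ko}. Cantor fibres are used to obtain $G_\delta$-points in~\cite{JKS}. The new difficulty is to keep the forcing ccc at all nodes of cofinality $\omega_1$. We do this with rings of clopen sets built along a square sequence, and with conditions that promise to respect finitely many earlier rings.

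\subsection*{Status of the problems}
Hu\v{s}ek's dichotomy is thus independent of $\mathsf{ZFC}$. So is the statement, studied by Juh\'asz in~\cite{Ju}, that every compact space of countable tightness has a point of character at most $\aleph_1$. Since adding Cohen reals preserves $\square_{\omega_1}$, both can fail with an arbitrarily large continuum. We do not decide whether $\mathsf{ZFC}$ proves that compact spaces with a small diagonal are metrizable.

\section{Preliminaries}

\subsection{$\omega_1$-free spaces}

An \emph{elementary sequence} is a continuous sequence $\langle M_\alpha:\alpha<\omega_1\rangle$ of countable elementary substructures of some $H(\theta)$ with $\langle M_\beta:\beta\le\alpha\rangle\in M_{\alpha+1}$ for all $\alpha$. A space $X$ is \emph{L-reflecting} if, for some regular $\theta$ with $X\in H(\theta)$, every countable $M_0\prec H(\theta)$ that contains $X$ begins an elementary sequence whose union meets $X$ in a Lindel\"of subspace. It has a \emph{small diagonal} if no $\omega_1$-sequence off the diagonal of $X^2$ has a tail in every neighbourhood of the diagonal; such a space is $\omega_1$-free.

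\begin{proposition}\label{facts}
Let $X$ be compact and $\omega_1$-free.
\begin{enumerate}
\item $X$ has countable tightness \cite{JS}. Hence so do its continuous images, and its closed subspaces have countable local $\pi$-bases at all points \cite{Sh}.
\item If $X$ is not first-countable then neither is some closed separable subspace \cite[Theorem~1.3]{DH1}.
\item If $X$ is first-countable, L-reflecting and has a small diagonal then it is metrizable \cite[Theorem~1.2]{DH1}.\qed
\end{enumerate}
\end{proposition}

The next lemma is a variant of \cite[Theorem~1.4]{DH1}.

\begin{lemma}\label{net}
Let $X$ be compact and $\omega_1$-free and let $e:\omega\to X$. Let $\mathcal F$ be a countable filter base on $\omega$ that contains the cofinite sets, and let $x\in K=\bigcap_{F\in\mathcal F}\cl e[F]$. There is a countable family $\mathcal A$ of infinite pseudointersections of $\mathcal F$ such that every neighbourhood of $x$ contains $e[a]$ for some $a\in\mathcal A$.
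\end{lemma}

\begin{proof}
Let $\langle F_m:m<\omega\rangle$ be decreasing and cofinal in $\mathcal F$. Each member of a countable local $\pi$-base at $x$ in $K$ contains a non-empty set $K\cap\bigcap_mO_m$, where the $O_m$ are open in $X$ and $\cl O_{m+1}\subseteq O_m$. Choose $n_0<n_1<\cdots$ with $n_m\in F_m$ and $e(n_m)\in O_m$. All cluster points of $\langle e(n_m):m<\omega\rangle$ lie in $K\cap\bigcap_mO_m$. Let $\mathcal A$ consist of the tails of the countably many sets $\{n_m:m<\omega\}$ so obtained.
\end{proof}

\subsection{Fresh sequences}

Call a sequence \emph{fresh} over a model if its length has cofinality $\omega_1$, all its proper initial segments belong to the model, and the sequence itself does not. The following is well known.

\begin{lemma}\label{fresh}
A poset with a ccc square adds no fresh sequences. Neither does a finite support iteration of ccc posets that add no fresh sequences.
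\end{lemma}

\begin{proof}
Suppose $p$ forces that $t$ is fresh. Choose increasing ordinals $\xi_i$ and conditions $a_i,b_i\le p$, for $i<\omega_1$, such that $a_i$ and $b_i$ decide $t\rs\xi_i$ in the same way and $t\rs\xi_{i+1}$ in different ways. The pairs $(a_i,b_i)$ form an antichain.

For an iteration of length $\alpha$ we use induction. Let $t\in V_\alpha$ have length of cofinality $\omega_1$ and all its proper initial segments in $V$. It suffices to show that $t\in V_\gamma$ for some $\gamma<\alpha$. For successor $\alpha$ this is the hypothesis. Let $\alpha$ be a limit and suppose $p$ forces the contrary. Take $p_i\le p$ deciding $t\rs\xi_i=s_i$, where $\langle\xi_i:i<\omega_1\rangle$ is increasing and cofinal in the length of $t$. We may assume that the supports form a $\Delta$-system with root below some $\gamma<\alpha$. By the ccc some generic $G$ contains uncountably many $p_i$. Any two $p_i$ with $p_i\rs\gamma\in G$ are compatible, so $t=\bigcup\{s_i:p_i\rs\gamma\in G\}\in V_\gamma$, a contradiction.
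\end{proof}

\subsection{Two results on ccc posets}

These are needed only for Theorem~\ref{B}.

\begin{proposition}[{\cite[Theorem~4.4]{To}}]\label{tod}
Assume $\CH$. If an open graph on a separable metrizable space is not countably chromatic, then there is an uncountable set of vertices whose finite cliques, ordered by reverse inclusion, form a ccc poset.\qed
\end{proposition}

\begin{proposition}[\cite{JK}]\label{jk}
After forcing with a poset all of whose finite powers are ccc, the ground model points of $[0,1]^{\omega_1}$ form a Lindel\"of subspace.\qed
\end{proposition}

\section{Forcing a counterexample}

Fix a $\square_{\omega_1}$-sequence $\langle C_\xi\rangle$. Thus, for limit $\xi<\omega_2$, the set $C_\xi$ is closed and unbounded in $\xi$ and has order type at most $\omega_1$. Moreover $C_\gamma=C_\xi\cap\gamma$ whenever $\gamma$ belongs to $C'_\xi$, the set of limit points of $C_\xi$ below $\xi$.

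\subsection{Spaces along branches}

Let $\Sigma=2^\omega$. A \emph{node} is a sequence $t\in\Sigma^\xi$ with $\xi<\omega_2$. We write $|t|=\xi$ and call the proper initial segments of $t$ its \emph{predecessors}. Points of $\Sigma^\xi$ are also viewed as functions from $\xi\times\omega$ to $2$.

To each node $t$ we shall attach a compact set $Z_t$ and a continuous map $f_t:Z_t\setminus\{t\}\to\Sigma$. The set is determined by the earlier maps:
\[
Z_t=\{z\in\Sigma^{|t|}: z(\eta)=f_{t\rs\eta}(z\rs\eta)\text{ whenever }\eta<|t|\text{ and }z\rs\eta\ne t\rs\eta\}.
\]
So $Z_{s^\frown y}$ is the union of $\{s\}\times\Sigma$ and the graph of $f_s$, and at limits we have an inverse limit. Restriction maps $Z_t$ onto $Z_{t\rs\eta}$, and every point other than $t\rs\eta$ has exactly one preimage. We identify subsets of $Z_{t\rs\eta}$ with their preimages in $Z_t$.

A \emph{piece} of $Z_t$ is a clopen subset that does not contain $t$. A clopen set is supported by a finite subset of $|t|\times\omega$. We use such finite descriptions to interpret clopen sets, the maps $f_t$ and the spaces $Z_t$ in larger models. By compactness, inclusion between clopen sets is absolute, and so is the notion of saturation defined next.

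\subsection{Rings and promises}

With $Z_t$ we shall choose a ring $R_t$ of pieces, that is, a family closed under finite unions and differences. For $\gamma\le|t|$, two points of $Z_t$ are \emph{$\gamma$-equivalent} if neither extends $t\rs\gamma$ and they belong to the same members of $R_{t\rs\gamma}$. For a finite set $\Gamma$ we write $z\sim_\Gamma z'$ if $z$ and $z'$ are $\gamma$-equivalent for some $\gamma\in\Gamma$.

A function $g$ is \emph{$\Gamma$-saturated off $K$} if $g(z)=g(z')$ whenever $z\sim_\Gamma z'$ and $z,z'\notin K$. This applies to sets through their characteristic functions. We omit $K$ when it is empty, and write $\gamma$ for $\{\gamma\}$. By compactness, if $A$ is clopen and $\gamma$-saturated and $K\in R_{t\rs\gamma}$, then $A\cap K\in R_{t\rs\gamma}$.

The rings will have the following properties, where $\xi=|t|$.
\begin{itemize}
\item[(R1)] $R_t$ is countable unless $\cf\xi=\omega_1$.
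\item[(R2)] If $\xi$ is a limit and $\gamma\in C'_\xi$, then $R_{t\rs\gamma}\subseteq R_t$ and all members of $R_t$ are $\gamma$-saturated. If $C'_\xi$ is cofinal in $\xi$, then $R_t=\bigcup_{\gamma\in C'_\xi}R_{t\rs\gamma}$.
\item[(R3)] For every finite $\Gamma\subseteq\xi$, every piece of $Z_t$ is contained in a $\Gamma$-saturated member of $R_t$.
\end{itemize}

The poset $\QQ_t$ consists of the triples $(U^0,U^1,\Gamma)$, where $U^0,U^1\in R_t$ are disjoint and $\Gamma\subseteq\xi$ is finite; we call $\Gamma$ the \emph{promise}. We put $(\bar U^0,\bar U^1,\bar\Gamma)\le(U^0,U^1,\Gamma)$ if $\bar U^0\supseteq U^0$, $\bar U^1\supseteq U^1$, $\bar\Gamma\supseteq\Gamma$, and both $\bar U^0$ and $\bar U^1$ are $\Gamma$-saturated off $U^0\cup U^1$. This relation is transitive.

A promise can always be enlarged, so $\QQ_t$ is $\sigma$-centred if $R_t$ is countable. Also, if $L\in R_t$ is $\Gamma$-saturated, then we may add $L\setminus(U^0\cup U^1)$ to either $U^0$ or $U^1$. By (R3), a generic filter therefore defines a continuous $\xi$-saturated function $c:Z_t\setminus\{t\}\to2$. If $(U^0,U^1,\Gamma)$ is in the filter, then $c$ is $0$ on $U^0$, is $1$ on $U^1$, and is $\Gamma$-saturated off $U^0\cup U^1$.

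We force with the finite support product of $\omega$ copies of $\QQ_t$. This gives functions $c_n$, and we put $f_t(z)(n)=c_n(z)$. The extensions just described yield the following by density.
\begin{itemize}
\item[(G1)] Every member of $\QQ_t$ belongs to one of the $\omega$ generic filters.
\item[(G2)] For every $n$ and finite $\Gamma\subseteq\xi$, the function $c_n$ is $\Gamma$-saturated off some member of $R_t$.
\item[(G3)] Suppose $A\subseteq Z_t\setminus\{t\}$ is in the model over which we force and $t\in\cl A$. Then for every piece $K$ and $\sigma\in2^{<\omega}$ there is $z\in A\setminus K$ with $\sigma\subseteq f_t(z)$.
\end{itemize}

\subsection{The iteration}

We define a finite support iteration $\langle\PP_\alpha:\alpha\le\omega_2\rangle$, with intermediate models $V_\alpha$. At a limit stage $\alpha$ we \emph{treat} the set $T_\alpha$ of all nodes in $V_\alpha$ that are still untreated, but all of whose predecessors have been treated. That is, we choose $R_t$ for each $t\in T_\alpha$ and force with the finite support product $\QQ_\alpha$ of one copy of $\QQ_t$ for each $(t,n)\in T_\alpha\times\omega$. The component of a condition in that copy is its \emph{entry} at $(t,n)$; an absent entry is read as $(\emptyset,\emptyset,\emptyset)$.

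At the remaining stages we may use any ccc poset that adds no fresh sequences. The trivial poset will do until Subsection~\ref{MA}. Stages increase strictly along a branch, so $t$ is not treated before stage $|t|$.

\begin{lemma}
The rings can be chosen to satisfy {\rm(R1)--(R3)}.
\end{lemma}

\begin{proof}
Put $R_\emptyset=\{\emptyset\}$. Next let $t=s^\frown y$ with $|s|=\xi$, let $c_n$ be the coordinates of $f_s$, and put $B_n=\{z\in Z_t:z(\xi,n)\ne y(n)\}$. We claim that there is $L_0\in R_s$ with this property:
\begin{quote}
for all finite $\Gamma\subseteq\xi$ and all $L\in R_s$ there is $n$ such that $L_0\cup B_n$ is $\Gamma$-saturated and contains $L$.
\end{quote}
If the empty set does not work, there are $\Gamma_0$ and $L_0$ such that no $\Gamma_0$-saturated $B_n$ contains $L_0$. We enlarge $L_0$ to make it $\Gamma_0$-saturated. Given $\Gamma$ and $L$, we may assume that $\Gamma\supseteq\Gamma_0$ and that $L\supseteq L_0$ is $\Gamma$-saturated. By (G1), the condition $(L_0,L\setminus L_0,\Gamma)$ is in the $n$th generic filter for some $n$. Then $c_n$, and hence $B_n$, is $\Gamma_0$-saturated. So $B_n$ does not contain $L_0$, which means that $y(n)=0$. Therefore $L_0\cup B_n=L\cup B_n$, and this set is $\Gamma$-saturated. The claim follows.

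Let $R_t$ be the countable ring generated by $L_0$ and the $B_n$. Its members are $\xi$-saturated, so in (R3) we need only consider $\Gamma\subseteq\xi$. A piece of $Z_t$ is covered by some $L\in R_s$ and finitely many sets $B_m$. By (G2) we may enlarge $L$ so that these $B_m$ are $\Gamma$-saturated off $L$. Their union with the set $L_0\cup B_n$ from the claim is as required.

Now let $\xi=|t|$ be a limit. If $C'_\xi$ is cofinal in $\xi$, define $R_t$ by (R2). The union is increasing by the coherence of the square sequence, and (R1)--(R3) follow from the inductive hypothesis.

Otherwise let $\gamma=\max(C'_\xi\cup\{0\})$, so that $C_\xi\setminus\gamma$ has order type $\omega$. Consider the countable ring generated by $R_{t\rs\gamma}$ and the rings $R_{t\rs(\eta+1)}$ with $\eta\in C_\xi\setminus\gamma$. Let $R_t$ consist of its $\gamma$-saturated members. Then (R2) holds, because for $\gamma'\in C'_\gamma$ any two $\gamma'$-equivalent points are $\gamma$-equivalent. For (R3), apply (R3) at $t\rs(\eta+1)$ to $\Gamma\cup\{\gamma\}$, with $\eta$ large enough.
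\end{proof}

For $\delta<|t|$, the \emph{$\delta$th layer} of $Z_t$ is the set of points whose first difference from $t$ is at level $\delta$.

\begin{lemma}\label{layer}
No layer of $Z_t$ is contained in a piece.
\end{lemma}

\begin{proof}
We use induction on $|t|>\delta$. The case $|t|=\delta+1$ is clear. For a longer node $s^\frown y$, apply (G3) to the $\delta$th layer of $Z_s$. If $|t|$ is a limit, every piece of $Z_t$ is a piece of some earlier space.
\end{proof}

\subsection{The chain condition}

\begin{proposition}\label{ccc}
For every limit $\alpha<\omega_2$, all finite powers of $\QQ_\alpha$ are ccc in $V_\alpha$.
\end{proposition}

\begin{proof}
Assume this holds below $\alpha$. Then $\PP_\alpha$ is ccc and, by Lemma~\ref{fresh}, $V_\alpha$ contains no sequence that is fresh over an earlier $V_\beta$.

The poset $\QQ_\alpha$ is isomorphic to each of its finite powers, and its factors with countable rings are $\sigma$-centred. By the $\Delta$-system lemma it thus suffices to consider a product $\prod_{k<m}(\QQ_{t_k})^\ell$, where the $t_k\in T_\alpha$ are distinct and $\cf|t_k|=\omega_1$. The stages of the predecessors of $t_k$ are cofinal in $\alpha$. Indeed, if their supremum were $\beta<\alpha$, then $t_k$ would belong to $V_\beta$ and would have been treated there. In particular $\cf\alpha=\omega_1$.

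Let $p^*\in\PP_\alpha$ decide $m$, $\ell$ and the lengths $|t_k|$, and force that $\langle q_i:i<\omega_1\rangle$ is a sequence in this product. We shall find $i<j$ and an extension of $p^*$ that forces $q_i$ and $q_j$ to be compatible. Take an elementary sequence $\langle M_i:i<\omega_1\rangle$ in $V$ with all these data in $M_0$, and put $\beta_i=\sup(M_i\cap\alpha)$.

The $t_k$ are pairwise incomparable. So, by the ccc, $p^*$ forces that no two of them have a common predecessor treated at a stage $\ge\beta_0$. The changes that we make to entries for different $k$ will therefore concern different entries, and they are made simultaneously. We describe them for one node $t=t_k$, of length $\xi$. Apart from the conditions in $\PP_\alpha$ and the ordinals $i$, $j$, $i_0$ and $\beta_i$, every object below carries a suppressed index $k$.

\smallskip\emph{Step 1: levels.}
Put $\delta_i=\sup(M_i\cap\xi)$; this ordinal is in $C'_\xi$. For $\eta\in M_i\cap\xi$, some maximal antichain below $p^*$ in $M_i$ decides the stage $\gamma$ of $t\rs\eta$ and a $\PP_\gamma$-name for this node. Being countable, the antichain is contained in $M_i$. So $t\rs\delta_i$ belongs to $V_{\beta_i}$ and its predecessors are treated before $\beta_i$. Likewise, every $\gamma\in M_i\cap\alpha$ is exceeded by the stage of some $t\rs\eta$ with $\eta\in M_i$. Hence $p^*$ forces that $t\rs\delta_i$ is treated exactly at stage $\beta_i$.

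Write $R_i=R_{t\rs\delta_i}$. By (R1) and (R2), these countable rings form a continuous increasing sequence with union $R_t$.

\smallskip\emph{Step 2: a normal form.}
Consider triples $(K,g,\Gamma)$, where $K\in R_t$, the function $g:Z_t\to2^\ell$ is zero off $K$, and $K\cap g^{-1}(e)\in R_t$ for all $e\in2^\ell$. Such a triple represents the member of $(\QQ_t)^\ell$ whose $l$th component splits $K$ according to the $l$th coordinate of $g$ and has promise $\Gamma$. By (R3) these conditions are dense.

By Lemma~\ref{layer} we can extend such a condition to take any prescribed value at a new point of a given layer. So we extend $q_i$ to a triple $(K_i,g_i,\Gamma_i)$ such that each $e\in2^\ell$ is the value of $g_i$ at some point $z_e$ of the $\delta_i$th layer.

The $i$th and $j$th triples are compatible if there is a $\Gamma_i$-saturated piece $L\supseteq K_i$ such that
\begin{equation}\label{goal}
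g_j=g_i\text{ on }L,\quad\text{and}\quad g_j\text{ is $\Gamma_i$-saturated off }L.
\end{equation}
Indeed, take a $(\Gamma_i\cup\Gamma_j)$-saturated $K\in R_t$ that contains $K_i\cup K_j$. Then $(K,g_j,\Gamma_i\cup\Gamma_j)$ is a common extension. It keeps the promise $\Gamma_j$ because $g_j$ is zero off $K_j$. It keeps $\Gamma_i$ because two $\sim_{\Gamma_i}$-related points outside $K_i$ are either both in $L$, where $g_j$ is zero at both, or both outside $L$.

\smallskip\emph{Step 3: the conditions $p_i$.}
Fix a limit ordinal $i$. The point $z_e$ is the only extension of $z_e\rs(\delta_i+1)$ in $Z_t$. So there is a finite $v_i\subseteq(\delta_i+1)\times\omega$ such that, for every $e$, the function $g_i$ has value $e$ at all points that agree with $z_e$ on $v_i$. Choose $p_i\le p^*$ that decides
\begin{itemize}
\item $\Gamma_i$, $v_i$, and finite descriptions of $K_i$ and $g_i$;
\item an index $i'$ such that all sets $K_i\cap g_i^{-1}(e)$ are in $R_{i'}$;
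\item the values $\sigma^i_e(n)=z_e(\delta_i,n)$ for $(\delta_i,n)\in v_i$.
\end{itemize}
Put $\sigma^i_e(n)=0$ for all other $n$. Let $w_i\supseteq v_i$ be a finite set that supports $K_i$ and $g_i$.

We strengthen $p_i$ and enlarge $w_i$ so that the following holds for each $(\eta,n)\in w_i$ with $\eta\ge\delta_i$.
\begin{quote}
The condition $p_i$ decides the stage $\gamma$ of $t\rs\eta$ and a $\PP_\gamma$-name for this node. Moreover $p_i\rs\gamma$ decides the entry $(U^0_{\eta,n},U^1_{\eta,n},\Delta_{\eta,n})$ of $p_i(\gamma)$ at $(t\rs\eta,n)$, and its two sets are supported by $w_i\cap(\eta\times\omega)$.
\end{quote}
To achieve this, first decide stages and names for the levels already present. Then take the largest stage $\gamma$ not yet dealt with, over all $k$. Strengthen \emph{only} $p_i\rs\gamma$ to decide the relevant entries at $\gamma$, add their supports to $w_i$, and decide stages and names for the new levels. These stages are smaller than $\gamma$, so the process terminates.

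Put $w_i^-=w_i\cap(\delta_i\times\omega)$ and $w_i^+=w_i\setminus w_i^-$. Let $\Delta_i\subseteq\delta_i$ be the union of the promises $\Delta_{\delta_i,n}$ with $(\delta_i,n)\in w_i$. In $V_{\beta_i}$ choose a $\Delta_i$-saturated $H_i\in R_i$ that contains all points that differ from $t$ on $w_i^-$. It contains the sets $U^0_{\delta_i,n}$ and $U^1_{\delta_i,n}$, since these are pieces supported by $w_i^-$.

\smallskip\emph{Step 4: padding.}
Let $\Gamma\subseteq\delta_i$ be finite and let $L$ be a $\PP_{\beta_i}$-name for a member of $R_i$. To \emph{pad} the entry $(U^0,U^1,\Delta)$ at $(\eta,n)\in w_i^+$ with $(L,\Gamma)$ is to replace it by
\[
(U^0\cup(L'\setminus U^1),\,U^1,\,\Delta\cup\Gamma),
\]
where $L'\in R_{t\rs\eta}$ is $(\Delta\cup\Gamma)$-saturated and contains $L$. The new entry extends $(U^0,U^1,\Delta\cup\Gamma)$. The padded condition therefore forces:
\begin{itemize}
\item[(a)] if $z\in L$, then $z(\eta,n)=1$ if and only if $z\in U^1_{\eta,n}$;
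\item[(b)] if $z\sim_\Gamma z'$ and the two points agree on $w_i\cap(\eta\times\omega)$, then $z(\eta,n)=z'(\eta,n)$.
\end{itemize}
For (b), note that the two points are both in $U^0$, both in $U^1$, or both outside these sets.

Suppose (a) holds for all $(\eta,n)\in w_i^+$. Then for $z\in L$ we can compute $z\rs w_i$, and hence $g_i(z)$, from $z\rs w_i^-$ by a finite rule that does not depend on $L$ or $\Gamma$. Let $h_i\in V_{\beta_i}$ be the function on $H_i$ given by this rule. Padding all entries with $(H_i,\emptyset)$ leaves $p_i\rs\beta_i$ unchanged and forces $g_i\rs H_i=h_i$. As $g_i$ is $\delta_i$-saturated by (R2), it follows that $p_i\rs\beta_i$ forces the fibres of $h_i$ to be in $R_i$.

\smallskip\emph{Step 5: pressing down.}
Fix names for enumerations in type $\omega$ of all the rings $R_{i'}$. For limit $i$, strengthen $p_i\rs\beta_i$ to decide, for $H_i$ and for each set $h_i^{-1}(e)$, an index $i'<i$ and a position of that set in the enumeration of $R_{i'}$. By Fodor's lemma there are $i_0$ and a stationary set of limit ordinals $i>i_0$ on which these data are constant, $p_i\rs\beta_i\in\PP_{\beta_{i_0}}$ and $\Delta_i\subseteq\delta_{i_0}$.

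Pass to an uncountable subset in which, whenever $i<j$,
\begin{itemize}
\item the support of $p_i$ and the stages found for $w_i^+$ lie below $\beta_j$;
\item $w_i\subseteq\delta_j\times\omega$ and $\Gamma_i\subseteq\delta_j$;
\item $p_i$ forces all sets $K_i\cap g_i^{-1}(e)$ to be in $R_j$.
\end{itemize}
By the ccc there are $i<j$ in this set such that $p_i\rs\beta_i$ and $p_j\rs\beta_j$ have a common extension $r\in\PP_{\beta_{i_0}}$. This condition forces $H_i=H_j$ and $h_i=h_j$; we write $H$ and $h$.

\smallskip\emph{Step 6: amalgamation.}
Let $r_1$ be $r$ followed by $p_i\rs[\beta_i,\alpha)$, with the entries at all members of $w_i^+$ padded with $(H,\Delta_j)$. Then $r_1\in\PP_{\beta_j}$ extends both $p_i$ and $p_j\rs\beta_j$. It forces $g_i=h$ on $H$. Since all points outside $H$ agree on $w_i^-$, it also forces, by (b), that $g_i$ is $\Delta_j$-saturated off $H$.

From now on the sets $U^0_{\eta,n}$, $U^1_{\eta,n}$ and $\Delta_{\eta,n}$ are those of $p_j$. Work in $V_{\beta_j}$ below $r_1$, and choose a $(\Gamma_i\cup\Delta_j)$-saturated $L\in R_j$ that contains $H\cup K_i$. For each $(\delta_j,n)\in w_j$, split $L$ into two members $\bar U^0_n,\bar U^1_n$ of $R_j$ as follows.
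\begin{itemize}
\item A point of $H$ is in $\bar U^1_n$ if and only if it is in $U^1_{\delta_j,n}$.
\item A point $z\in L\setminus H$ is in $\bar U^1_n$ if and only if $\sigma^j_{g_i(z)}(n)=1$.
\end{itemize}
Two $\sim_{\Delta_j}$-related points are both in $H$, both in $L\setminus H$, or both outside $L$. In the second case $g_i$ has the same value at them. So $(\bar U^0_n,\bar U^1_n,\Delta_{\delta_j,n}\cup\Gamma_i)$ extends the entry of $p_j$ at $(t\rs\delta_j,n)$.

Let $r_2$ be $r_1$ followed by $p_j\rs[\beta_j,\alpha)$, with these new entries at level $\delta_j$, and with the entries at the higher members of $w_j^+$ padded with $(L,\Gamma_i)$. Then $r_2$ extends $p_i$ and $p_j$. We check that it forces~\eqref{goal}.

On $H$, clause (a) holds for all members of $w_j^+$, so $g_j=h=g_i$ there. A point $z\in L\setminus H$ agrees with $t$ on $w_j^-$, and its coordinates in $w_j$ at level $\delta_j$ are given by $\sigma^j_{g_i(z)}$. By the choice of $v_j$ we get $g_j(z)=g_i(z)$.

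Finally let $z\sim_{\Gamma_i}z'$ be outside $L$. These points agree on $w_j^-$. They agree on the part of $w_j$ at level $\delta_j$ by the new promises, and on the rest of $w_j$ by (b). Hence $g_j(z)=g_j(z')$.
\end{proof}

It follows that $\PP_{\omega_2}$ is ccc.

\subsection{The space}

We work in $V_{\omega_2}$. Every node is coded by a subset of $\omega_1$, so it belongs to some $V_\alpha$ with $\alpha<\omega_2$. By induction on length, every node is treated. We define $Z_x$ for \emph{branches} $x\in\Sigma^{\omega_2}$ by the same formula as for nodes.

Let $T$ be the set of all nodes. For $u\in\Sigma^T$ and a node or branch $t$, put $u_t=\langle u(t\rs\eta):\eta<|t|\rangle$. Our space is
\[
X=\{u\in\Sigma^T:u_t\in Z_t\text{ for all }t\in T\}.
\]
It is a closed subspace of a Cantor cube.

For a branch $x$ define $u^x$ recursively: $u^x(t)=x(|t|)$ if $t\subseteq x$, and $u^x(t)=f_t(u^x_t)$ otherwise. In the second case $u^x_t\ne t$, because these sequences differ at the level where $t$ leaves $x$. By induction, $u^x$ belongs to $X$ and is the only $u\in X$ with $u_x=x$. Every $u\in X$ has this form: take $x(\xi)=u(x\rs\xi)$.

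Thus $u\mapsto u_x$ is a continuous map from $X$ to $Z_x$ whose fibre over $x$ is $\{u^x\}$. By compactness, $u^x$ has character at most $\aleph_2$. If the branch $x_\xi$ first differs from $x$ at $\xi$, then $\langle u^{x_\xi}:\xi<\omega_2\rangle$ converges to $u^x$. So $X$ is infinite and the character of $u^x$ is exactly $\aleph_2$.

\begin{proposition}
$X$ contains no converging sequence of length $\omega$ or $\omega_1$.
\end{proposition}

\begin{proof}
Such a sequence, with limit $u^x$, yields points $z_i\in Z_x\setminus\{x\}$ that tend to $x$. Take a successor $\xi<\omega_2$ with $z_i\rs\xi\ne x\rs\xi$ for all $i$. By (R1) and (R3), countably many pieces cover all the $z_i$. If the length is $\omega_1$, one piece contains uncountably many terms, which is impossible.

Suppose the length is $\omega$. The sequence $\langle z_i\rs\xi:i<\omega\rangle$ belongs to some $V_\beta$ with $\beta<\omega_2$. Take $\eta\ge\max\{\beta,\xi\}$ and let $s=x\rs\eta$; this node is treated at a stage $\alpha\ge\beta$. Since $z_i\rs\eta$ is the unique extension of $z_i\rs\xi$ in $Z_s$, the set $A=\{z_i\rs\eta:i<\omega\}$ belongs to $V_\alpha$. Also $s\in\cl A$. By (G3), infinitely many $z\in A$ satisfy $f_s(z)(0)\ne x(\eta,0)$. So $z_i(\eta,0)\ne x(\eta,0)$ for infinitely many $i$, a contradiction.
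\end{proof}

By Proposition~\ref{facts}, $X$ has countable tightness. This proves Theorem~\ref{A}, except for its last sentence.

\subsection{Martin's Axiom}\label{MA}

Assume $\mathsf{GCH}$ in $V$. We use posets of size at most $\aleph_1$ at the successor stages, so that $2^{\aleph_1}=\aleph_2$ in every $V_\alpha$. By the usual bookkeeping, every poset on $\omega_1$ in the final model is considered at cofinally many of these stages. We follow a device of Devlin~\cite{De}.

Let $\mathbb A$ be the poset under consideration. If it is not ccc we do nothing. If it is ccc and adds no fresh sequences, we force with it. Otherwise some $a\in\mathbb A$ forces that $t$ is fresh. Let $\langle\xi_i:i<\omega_1\rangle$ be increasing and cofinal in the length of $t$, and let $S$ be the tree of all values that extensions of $a$ can give to the sequences $t\rs\xi_i$.

Antichains of $S$ give antichains of $\mathbb A$, and every element of $S$ has incomparable extensions. So $S$ has size $\aleph_1$ and has no uncountable chains. We specialize $S$ by finite conditions. This poset is ccc in all finite powers~\cite{BMR}, so it adds no fresh sequences. It gives $S$, and hence $\mathbb A$, an uncountable antichain.

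Consequently every poset on $\omega_1$ that is ccc in the final model has been used cofinally often. Thus $\MA$ and $\mathfrak c=\aleph_2$ hold there, and the proof of Theorem~\ref{A} is complete.

\section{Productively ccc extensions}

The proof of Theorem~\ref{B} follows the plan of~\cite{DH1}. The next lemma replaces the preservation of pre-Luzin gaps in that paper. The graph in its proof also appears in~\cite{DH2}, in an argument from $\mathsf{PFA}$.

\begin{lemma}\label{interp}
Let $W$ satisfy $\CH$, and let $E\subseteq\omega$ belong to a productively ccc extension of $W$. There is a countable family $\mathcal C\subseteq\pow(\omega)$ in $W$ such that, whenever $a\subseteq E$ and $b\subseteq\omega\setminus E$ are in $W$, some $c\in\mathcal C$ contains $a$ and is disjoint from $b$.
\end{lemma}

\begin{proof}
Work in $W$, and let $\QQ$ be the poset. Let $Y$ be the set of pairs $y=(a,b)$ for which some $q_y\in\QQ$ forces $a\subseteq E$ and $b\cap E=\emptyset$. Join $(a,b)$ and $(a',b')$ if $(a\cap b')\cup(a'\cap b)\ne\emptyset$. This is an open graph, and adjacent vertices have incompatible conditions $q_y$.

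If the graph is not countably chromatic, take the ccc poset of cliques from Proposition~\ref{tod}. The pairs $(\{y\},q_y)$ form an uncountable antichain in its product with $\QQ$, which is impossible. So $Y$ is a union of countably many independent sets $I$. Let $\mathcal C$ consist of the corresponding sets $\bigcup\{a:(a,b)\in I\}$.
\end{proof}

Let $\PP$ be as in Theorem~\ref{B}, and let $G$ be generic. In $V[G]$ let $X\subseteq[0,1]^\kappa$ be compact and $\omega_1$-free, let $\theta$ be large, and let $M'\prec H(\theta)$ be countable with $X\in M'$. Take an elementary sequence $\langle M_\alpha:\alpha<\omega_1\rangle$ in $V$, with union $M$, such that $M_0$ contains $\PP$, $\kappa$ and names for $X$ and $M'$. Put $N_\alpha=M_\alpha[G]$, $N=M[G]$ and $W=V[G\cap M]$.

We use the standard facts reviewed in \cite[Section~2.2]{DH1}. The $N_\alpha$ form an elementary sequence in $V[G]$. By $\CH$ the model $M$ is closed under $\omega$-sequences. As $\PP$ is ccc, $\PP\cap M$ is a complete suborder of size at most $\aleph_1$. Hence $W$ satisfies $\CH$ and $V[G]$ is a productively ccc extension of $W$. Each statement about names in $M$ is decided by a member of $G\cap M$. The models $N$ and $W$ have the same subsets of $\omega$, and so the same countable families of such sets.

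For $e:\omega\to X$ and $\calU\subseteq\pow(\omega)$ put $K(\calU)=\bigcap_{U\in\calU}\cl e[U]$.

\begin{lemma}\label{star}
Let $e:\omega\to X$ be in $N$ and let $O\subseteq X$ be open. For all sufficiently large $\alpha$, if $\calU\in N$ is an ultrafilter of $\pow(\omega)\cap N_\alpha$, then $K(\calU)\cap N$ does not meet both $O$ and $X\setminus\cl O$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{interp} to $E=e^{-1}[O]$, and take $\alpha$ with $\mathcal C\subseteq N_\alpha$. Suppose $K(\calU)\cap N$ meets both sets, so that $\calU$ is not principal. Lemma~\ref{net}, applied in $N$, gives infinite pseudointersections $a,b\in N$ of $\calU$ with $a\subseteq E$ and $b\cap E=\emptyset$. Some $c\in\mathcal C$ contains $a$ and misses $b$. Then neither $c$ nor its complement can belong to $\calU$.
\end{proof}

\subsection*{Proof that $X$ is first-countable}

Otherwise, by Proposition~\ref{facts}, there are $e$ and $z$ in $N_0$ such that $z$ is a point of $Y=\cl e[\omega]$ that is not a $G_\delta$ in $Y$. For each $\alpha$ choose, in $N_{\alpha+1}$, a point $y_\alpha\in Y\setminus\{z\}$ that lies in all open neighbourhoods of $z$ from $N_\alpha$. These points are distinct.

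Choose also, in $N_{\alpha+1}$, an ultrafilter $\calU_\alpha$ of $\pow(\omega)\cap N_\alpha$ with $y_\alpha\in K(\calU_\alpha)$. Then $z\in K(\calU_\alpha)$ too, for otherwise an open neighbourhood of $z$ in $N_\alpha$ would miss $y_\alpha$. By Lemma~\ref{star}, the closure of each neighbourhood of $z$ contains $y_\alpha$ for all large $\alpha$. So the $y_\alpha$ converge to $z$, a contradiction.

\subsection*{Proof that $X$ is L-reflecting}

We may put $M'$ in front of the sequence $\langle N_\alpha:\alpha<\omega_1\rangle$, so it suffices to show that $X\cap N$ is Lindel\"of. Let $\pi$ be the projection onto $[0,1]^{\kappa\cap M}$. Each point of $X\cap N$ has a countable local base in $N$. Hence $\pi$ maps $X\cap N$ homeomorphically onto $S=\pi[X\cap N]$. This set can be computed from $G\cap M$, so it is in $W$. By Proposition~\ref{jk} it remains to show that $S$ is closed in $W$.

Let $z\in W$ be in the closure of $S$. Since $\pi[X]$ is compact and has countable tightness, $z\in\cl\pi[X\cap N_\delta]$ for some $\delta$. Let $e\in N$ map $\omega$ onto $X\cap N_\delta$. In $W$ take an ultrafilter $\calU$ along which $\pi\circ e$ tends to $z$. The sets $K_\alpha=K(\calU\cap N_\alpha)$ are decreasing and belong to $N$. Each of them contains the non-empty set $K(\calU)$, which $\pi$ maps to $z$. So if some $K_\alpha$ is a singleton, then $z\in S$.

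Otherwise every $K_\alpha\cap N$ has at least two points. By Lemma~\ref{star} and compactness, $\bigcap_\alpha\cl(K_\alpha\cap N)$ consists of a single point $x$, and every neighbourhood of $x$ contains some $K_\alpha\cap N$. Choose $x_\alpha\in(K_\alpha\cap N)\setminus\{x\}$. An injective cofinal subsequence of these points converges to $x$, a contradiction.

The assertion about small diagonals follows from Proposition~\ref{facts}(3). This completes the proof of Theorem~\ref{B}.

\section{Questions}

\subsection*{Longer sequences}
Every point of the space in Theorem~\ref{A} is the limit of an $\omega_2$-sequence.

\begin{question}
Does every infinite compact space contain a converging sequence of length $\omega$, $\omega_1$ or $\omega_2$?
\end{question}

\subsection*{The ground model}
The square sequence was used to make $R_t$ a continuous union of countable rings, each of which saturates all later ones.

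\begin{question}
Can a counterexample to Hu\v{s}ek's dichotomy be added by a ccc poset over every ground model?
\end{question}

\subsection*{Small diagonals}
Our space does not have a small diagonal. Each of its clopen sets splits only finitely many fibres of the map $u\mapsto u(\emptyset)$. So pairs of distinct points chosen from $\aleph_1$ different fibres converge to the diagonal. A nonmetrizable compact space with a small diagonal, if there can be one, will need a different construction.

\end{document}
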